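\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}
\newtheorem{hypo}[thm]{Hypothesis}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mcX}{\mathcal{X}}
\newcommand{\mcY}{\mathcal{Y}}
\newcommand{\mcR}{\mathcal{R}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\mfS}{\mathfrak{S}}
\newcommand{\mfM}{\mathfrak{M}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
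\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\inv}{inv}

\title[Hasse principle over large constant fields]
{Hasse principle for separably rationally connected varieties over global function fields with large constant field}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We prove the Hasse principle for smooth separably rationally connected complete intersections of dimension at least $3$ over global function fields, in all degrees and all characteristics, when the constant field is large in terms of the genus, the height and the ambient dimension. Over any constant field, an ad\`elic point can be approximated over every constant field extension of large degree. For an arbitrary separably rationally connected variety these statements hold with the Brauer--Manin obstruction, provided that the characteristic $p$ does not divide the torsion order. Without this proviso, approximation holds over the constant field extensions of large $p$-power degree. For cubics and intersections of two quadrics we obtain the Hasse principle in dimension at least $3$ over every global function field.
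\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A projective variety $X$ over a global field $K$ can have a rational point only if its set $X(\AAA)$ of ad\`elic points is non-empty. It satisfies the Hasse principle if this condition is also sufficient. Call $X$ \emph{SRC} if it is smooth, projective, of positive dimension and geometrically separably rationally connected. For such varieties a conjecture of Colliot-Th\'el\`ene \cite{CT} predicts that $X(K)$ is dense in the Brauer--Manin set $X(\AAA)^{\Br}$. For complete intersections of dimension at least $3$ it predicts the Hasse principle.

Let $K=\FF_q(B)$, where $B$ is a smooth projective geometrically connected curve. Let $p$ be the characteristic and put $K_n=\FF_{q^n}(B)$. Tian \cite{T1} proved the Hasse principle over $K$ for smooth quadrics when $p\geq 3$, for smooth cubic hypersurfaces of dimension at least $4$ when $p\geq 7$, and for smooth intersections of two quadrics of dimension at least $3$ when $p\geq 3$. Our first result allows any degrees and any characteristic.

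\begin{thm}\label{thm:ci}
Let $X\subset \PP^N_K$ be an SRC complete intersection of dimension at least $3$ with $X(\AAA)\neq\emptyset$.
\begin{enumerate}
\item $X(K_n)\neq\emptyset$ for every sufficiently large $n$.
\item $X(K)\neq\emptyset$ if $q\geq q_0$. Here $q_0$ depends only on $N$, the genus of $B$ and the height of the equations of $X$, and not on $p$.
\end{enumerate}
\end{thm}

The height of a point of $\PP^r(K)$ is the degree of the corresponding map $B\to\PP^r$. A general Fano complete intersection is SRC in every characteristic \cite{CZ}. Every smooth one of index at least $2$ is SRC when $p$ exceeds the degrees \cite{STZ}. The existence of points over $K_n$ for sufficiently \emph{divisible} $n$ is Tsen's theorem; part (1) requires no divisibility.

The \emph{torsion order} of an SRC variety $V$ over an algebraically closed field is the least $\nu>0$ such that $\nu(\Delta_V-V\times\mathrm{pt})$ is rationally equivalent to a cycle supported on $D\times V$ for some divisor $D$. It exists by \cite{BS}, and it is $1$ if $V$ is rational. We call an SRC variety \emph{admissible} if, over the algebraic closure, it is a complete intersection of dimension at least $3$ or its torsion order is invertible in the ground field. Fix a projective model $\mcX\to B$ of $X$, so that points can be compared modulo an effective divisor $\mfm$ on $B$.

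\begin{thm}\label{thm:bm}
Let $X$ be any SRC variety over $K$, let $x\in X(\AAA)^{\Br}$, and let $\mfm$ be an effective divisor on $B$. There is an $a\geq 0$ such that, for every sufficiently large multiple $n$ of $p^a$, some point of $X(K_n)$ agrees with $x$ modulo $\mfm$. If $X$ is admissible, one can take $a=0$.
\end{thm}

\begin{thm}\label{thm:uniform}
Let $H\subset\PP^r_\ZZ$ be a locally closed subscheme, let $\mathcal V\to H$ be a smooth projective family with admissible fibers, and let $h\geq 0$. There is a $q_0$ with the following property. Suppose that $q\geq q_0$, that $B$ has genus at most $h$, and that $X$ is the fiber over a point of $H(K)$ of height at most $h$. If $X(\AAA)^{\Br}\neq\emptyset$, then $X(K)\neq\emptyset$.
\end{thm}

For the varieties of \cite{T1} the size of the constant field plays no role. Leaving aside quadrics, for which the result is classical, we get the following.

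\begin{cor}\label{cor:low}
Let $X$ be a smooth cubic hypersurface or a smooth complete intersection of two quadrics over any global function field. If $\dim X\geq 3$, then $X$ satisfies the Hasse principle. If $\dim X=2$, the Brauer--Manin obstruction is the only obstruction to it.
\end{cor}

These results fall short of the conjecture in two ways. Outside Corollary \ref{cor:low} we do not produce a point over $K$ itself when $q$ is small, and we give no value for $q_0$. We also cannot remove the power of $p$ in Theorem \ref{thm:bm} when $X$ is not admissible.

Over $\FF_q(t)$ the circle method applies to hypersurfaces in sufficiently many variables; see Browning--Vishe \cite{BV} for cubics and Hase-Liu \cite{HL} for higher degrees. Tian and Zhang \cite{TZh} studied weak approximation for cubics and quartic del Pezzo surfaces.

For zero-cycles, away from $p$, the local-global principle was proved by Tian \cite{T2} for geometrically rational surfaces, and by Tian and Xu \cite{TX} for SRC varieties admitting a smooth model. The surface case of Corollary \ref{cor:low} is in \cite{T2} for intersections of two quadrics when $p\neq 2$. For cubic surfaces with $p\neq 3$ it follows from \cite{T2} and the theorem of Alexeev and Schreieder \cite{AS}. We use a theorem of \cite{TX} on one-cycles, but only at primes dividing the torsion order. Theorem \ref{thm:ci}, Corollary \ref{cor:low} and the case of geometrically rational varieties do not depend on it.

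As in \cite{T1}, which adapts a method of de Jong, He and Starr \cite{dJHS}, we look for a Galois invariant component of the space of sections by attaching rational curves in fibers. In \cite{T1} two sections are compared by means of an explicit ruled surface, after a study of the singular fibers. We compare them by regarding them as the two sheets of a degenerate double cover of $B$. A connectedness theorem shows that the two ways of ordering the sheets lie in one connected family.

Members of this family may break inside the singular fibers. Section \ref{sec:spec} removes this breaking without any information about those fibers. The idea of approximating a local family of sections by a global one goes back to Roth and Starr \cite{RS}. Combined with a degeneration of multisections as in \cite{GHS,dJS}, it also gives weak approximation over algebraically closed constant fields. We need this statement but claim no priority for it. Over the complex numbers it is in \cite{Wu}, whose introduction describes related work and an announcement by Starr and Tian.

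Section \ref{sec:broken} contains the deformation theory. Sections \ref{sec:conn} and \ref{sec:stable} show that rational curves act transitively on the stable components of the space of sections. Sections \ref{sec:ci} and \ref{sec:bm} produce an invariant component, and Section \ref{sec:proofs} deduces the results above.

\section{Models and broken sections}\label{sec:broken}

From now on $k$ is a perfect field, $B$ is a smooth projective geometrically connected curve over $k$, $K=k(B)$, and $X$ is an SRC variety over $K$. Individual curves and maps are taken over algebraically closed extensions of $k$. A \emph{trait} is the spectrum of a complete discrete valuation ring with algebraically closed residue field. We replace traits by extensions without comment.

We use the standard facts on free curves in \cite[II.3, II.7, IV.3]{Ko}. In particular, being SRC is an open condition in smooth projective families, and any finite subset of an SRC variety lies on a very free curve.

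\subsection{Models}

\begin{hypo}\label{hyp}
The morphism $\mcY\to B$ is smooth and quasi-projective with generic fiber $X$, and all its fibers are non-empty and geometrically irreducible. The set $S\subset B$ is finite and non-empty. Over $B^0=B\setminus S$ the morphism is projective with SRC fibers.
\end{hypo}

We write $\overline{\mcY}$ for a projective closure of $\mcY$ over $B$, and $\Theta$ for the relative tangent bundle of $\mcY$.

\begin{lem}\label{lem:model}
Let $x=(x_v)\in\prod_v X(K_v)$, and let $\mcX$ and $\mfm$ be as in the introduction. There is a model $\mcY\to\mcX$ satisfying Hypothesis \ref{hyp}, all of whose sections agree with $x$ modulo $\mfm$.
\end{lem}

\begin{proof}
Let $S$ contain the support of $\mfm$ and the places of bad reduction. For each $v\in S$, repeatedly dilate the model at the closed point of $x_v$. After finitely many steps the model is smooth along $x_v$ \cite[\S 3.3]{BLR}. After one more its special fiber is an affine space. After $r$ steps every section agrees with $x_v$ modulo $\mfm_v^r$.
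\end{proof}

\begin{lem}\label{lem:R}
The $K$-scheme of very free maps $\PP^1\to X$ has a connected component $\mcR$ such that $(ev_0,ev_\infty):\mcR\to X\times X$ has geometrically irreducible generic fiber.
\end{lem}

\begin{proof}
Over a perfect field, an SRC variety of dimension at least $3$ carries a geometrically irreducible family of very free curves through any finite set of rational points \cite[Theorem 16]{KS}. Apply this over the perfect closure of $K(X\times X)$ to the two generic points, lifted to $X\times\PP^2$ if $\dim X<3$. The generic fiber of $(ev_0,ev_\infty)$ is smooth, so its connected component containing this family is geometrically irreducible.
\end{proof}

We also write $\mcR$ for the corresponding component of the scheme of very free curves in the fibers of $\mcY$ over $B^0$.

\subsection{Broken sections}

A \emph{tree} in a variety is a morphism to it from a connected projective nodal curve of arithmetic genus $0$.

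\begin{defn}\label{def:broken}
Let $\Gamma\to T$ be a family of connected projective nodal curves. Let $\Gamma^0\subset\Gamma$ be open, smooth over $T$ and dense in every fiber. A \emph{fibration} is a smooth separated algebraic space $W\to\Gamma$ of finite type which is projective with SRC fibers over $\Gamma^0$. A tree is \emph{vertical} if it lies in one of these fibers.

A \emph{broken section} of $W_t$ is a map $f:C\to W_t$ obtained from a section, its \emph{handle}, by attaching vertical trees at distinct points. A \emph{tooth} is a very free curve in a fiber over $\Gamma^0_t$, attached at a smooth point of $C$.
\end{defn}

We impose no stability condition. Broken sections form an open substack $\mfS(W)$ of the algebraic stack of maps from nodal curves to the fibers of $W\to T$.

Let $f:C\to W_t$ be a broken section or a vertical tree, and let $E$ be an effective divisor in the smooth locus of $C$. Put
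\[
O(f,E)=\ker\bigl(H^0(C,f^*\Omega_{W_t}\otimes\omega_C(E))\to H^0(C,\Omega_C\otimes\omega_C(E))\bigr).
\]
This is Serre dual to $\mathrm{Ext}^2([f^*\Omega_{W_t}\to\Omega_C],\OO_C(-E))$. If $O(f,0)=0$, we call $f$ \emph{unobstructed}; the stack of maps is then smooth over $T$ at $f$. If $O(f,c)=0$ for a point $c$, we call $f$ \emph{free at $c$}; evaluation at the marked point is then a smooth morphism to $W$. For a section $s$ of $\mcY$, the space $O(s,E)$ is dual to $H^1(B,s^*\Theta(-E))$.

The next lemma is a form of the comb construction of \cite{GHS}.

\begin{lem}\label{lem:teeth}
Let $f:C\to W_t$ be a broken section or a vertical tree.
\begin{enumerate}
\item Let $f'$ be obtained by attaching, at a smooth point $c\notin E$, a vertical tree $R$ which is free at $c$. Then $O(f',E)\subset O(f,E)$. The map forgetting $R$, from such glued curves to pointed curves $(f,c)$, is smooth.
\item Suppose that $E$ lies on the handle or is a single point. One can attach teeth, avoiding any given finite set, so that $O(f',E)=0$. If $\Gamma_t$ is smooth or $f$ is a tree, one can also arrange that a general deformation of $f'$ has smooth domain.
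\end{enumerate}
\end{lem}

By (1), the tree $R$ can be carried along any deformation of $(f,c)$. We call this \emph{dragging} $R$.

\begin{proof}
(1) An element of $O(f',E)$ restricts on $R$ to an element of $O(R,c)=0$. So its restriction to $C$ has no pole at $c$ and lies in $O(f,E)$. The forgetful map is a base change of the evaluation map for $R$.

(2) Let $\eta$ be a non-zero section of $f^*\Omega_{W_t}\otimes\omega_C(E)$ with zero image in $\Omega_C\otimes\omega_C(E)$. If $\Gamma_t$ is smooth or $f$ is a tree, we allow the image to be torsion.

We claim that $\eta$ is non-zero on vertical tangent vectors at a general point of some component of $C$. Otherwise $\eta$ vanishes generically on the handle. It then vanishes on the whole handle, since near a node of $\Gamma_t$ it takes values in the conormal sheaf, which is locally free. On each tree $R$ it is now a section of $\omega_R(E)$. As $E$ has degree at most $1$ on $R$, we get $\eta=0$. This proves the claim.

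The tangent vectors of very free curves through a point fill a dense open subset of the tangent space. So we can attach a tooth, at a general point $c$ of that component, whose tangent vector $\xi$ satisfies $\langle\eta(c),\xi\rangle\neq 0$. Write the new node as $xy=0$. Extend $\eta$ by zero on the tooth. Its image at the node is a unit times $\langle\eta(c),\xi\rangle\,x\,dy$, which is non-zero. Hence the tooth lowers $\dim O(f,E)$ if $\eta\in O(f,E)$, and the first assertion follows by induction.

For the second, attach two disjoint sets of teeth. Choose each set so that its linear forms $\langle\eta(c),\xi\rangle$ have no common non-zero solution among the $\eta$ with torsion image. Then no non-zero section of $f'^*\Omega_{W_t}\otimes\omega$ has image supported at a single node. By duality, each node is smoothed by some first order deformation. Since $f'$ is unobstructed, a general deformation smooths them all.
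\end{proof}

\begin{defn}
Let $k$ be algebraically closed. Two sections of $\mcY$ are \emph{directly linked} if they are the handles of broken sections in the same connected component of $\mfS(\mcY)$. Being \emph{linked} is the equivalence relation that this generates.
\end{defn}

\section{Specialization of sections}\label{sec:spec}

In this section and the next, $k$ is algebraically closed and $\mcY$ satisfies Hypothesis \ref{hyp}. We study a family of covers of $B$, with maps to $\mcY$, in which some members contain a copy of $B$. The limit of the maps on this copy need not take values in $\mcY$ over $S$.

\begin{prop}\label{prop:spec}
Let $T$ be a normal variety and $Z\subset T$ a non-empty connected reduced closed subscheme. Let $U\to B\times T$ be an \'etale morphism from a variety, with a section $\iota$ over a neighborhood of $S\times Z$ in $B\times Z$. Let $\sigma:U\dashrightarrow\mcY$ be a rational map over $B$ which is defined at the generic points of the inverse image of $S$.

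Then $\mcY$ has a section. Moreover, as $z$ runs over the points of $Z$ such that $\sigma$ is defined on $\iota(S\times z)$, the sections $s_z=\sigma\circ\iota|_{B\times z}$ are all linked.
\end{prop}

\begin{proof}
We may shrink $U$ around $\iota(S\times Z)$. We may also replace $T$ by a normal variety proper and birational over it, since the inverse image of $Z$ is connected by Zariski's main theorem.

\smallskip
\emph{Step 1: an affine chart.} By flattening \cite{RG}, we may assume that the closure of the graph of $\sigma$ in $U\times_B\overline{\mcY}$ has one-dimensional fibers over $T$. It is then finite over the generic points of the fibers of $U\to T$. As $U$ is normal, $\sigma$ is defined at these points. So every $z\in Z$ gives a rational section $s_z$, which is a point of $X(K)$ if $z$ is closed.

Let $m=\dim X$ and embed $X$ in a projective space of larger dimension. A choice of $m+2$ linear forms gives a projection to $\PP^{m+1}$, with affine coordinates $x_0,\dots,x_m$. For a given point of $X(K)$, a general choice maps $X$ finitely and birationally onto a hypersurface $F=0$, and maps the point into
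\[
X^\circ=\{F=0,\ F_0\neq 0\}\subset\AAA^{m+1}_K,\qquad F_0=\partial F/\partial x_0.
\]
Being normal, $X^\circ$ is then identified with an open subset of $X$.

One choice works for all the $s_z$. Indeed, take the coefficients of the linear forms in a $k$-subspace $E\subset K$ of finite dimension $r>\dim Z$. A non-zero polynomial over $K$ in $M$ variables vanishes on a subset of codimension at least $r$ in $E^M$, by induction on $M$. So the constructible set of bad pairs in $Z\times E^M$ does not dominate $E^M$.

Choose an affine neighborhood $B_1$ of $S$ such that the same equations define an open subscheme $\mcX^\circ$ of $\mcY$ over $B_1\setminus S$. Shrink $U$ to lie over $B_1$. The points where $\sigma$ is not a morphism to the affine scheme $\mcX^\circ$ form a divisor, which contains the inverse image of $S$. After another flattening, its components dominating $T$ form the support of a relative effective Cartier divisor $D$. The other components are unions of components of fibers. They miss $\iota(S\times Z)$ because every $s_z$ lies in $X^\circ$, and we remove them.

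\smallskip
\emph{Step 2: a smooth model along $\sigma$.} Let $e$ be a local equation of $D$, let $\sigma_j$ be the coordinates of $\sigma$, and substitute
\[
x_0=\sigma_0+e^Ny_0,\qquad x_j=\sigma_j+e^{2N}y_j\quad(1\leq j\leq m).
\]
For $N$ large, $\widetilde F=F(x)/(e^NF_0(\sigma))$ is a polynomial in $y$ with regular coefficients, and $\widetilde F\equiv y_0$ modulo $e$. The schemes $\{\widetilde F=0,\ \partial\widetilde F/\partial y_0\neq 0\}$ glue to a smooth $U$-scheme which equals $\mcX^\circ$ off $D$. Glue this to $\mcY\times_B(U\setminus D)$. We get a smooth separated scheme $W_U\to U$ to which $\sigma$ extends as a section, given by $y=0$.

For $N$ large, the rational map $W_U\dashrightarrow\mcY$ is a morphism over the domain of definition of $\sigma$. To see this, cover the domain by finitely many open sets $\Spec A$, each mapped into an affine open set $\mcY'\subset\mcY$. Over $A[1/e]$, the complement of $\mcX^\circ\cap\mcY'$ in the hypersurface $F=0$ is disjoint from $\sigma$. So some $Q\in A[1/e][x]$ vanishes on it and has $Q(\sigma)=1$. Each of finitely many generators $g$ of $\OO(\mcY')$ can be written as $P/Q^j$ with $P\in A[1/e][x]$. For $N$ large, $Q\equiv 1$ and $P\equiv g(\sigma)$ modulo $eA[y]$. Hence $g$ is regular along $e=0$.

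\smallskip
\emph{Step 3: moving the model to $B$.} Let $T_z$ be the strict henselization of $T$ at a point $z\in Z$, not necessarily closed. Let $D^z$ be the union of the connected components of $D\times_TT_z$ through $\iota(S\times z)$. It is finite over $T_z$. By Nakayama's lemma it embeds as a closed subscheme of $B\times T_z$, and this subscheme contains $S\times T_z$.

A small open neighborhood of $D^z$ in $U\times_TT_z$, together with the open set $\Gamma^0=(B\times T_z)\setminus D^z$, is an elementary Nisnevich cover of $B\times T_z$. So $W_U$ and $\mcY\times_B\Gamma^0$ glue to a fibration $W^z\to B\times T_z$. It has the following properties.
\begin{enumerate}
\item[(a)] Over $Z\times_TT_z$, the rational section $\sigma\circ\iota$ of $W^z$ is defined near $D^z$. In particular $s_z$ is a section of the special fiber.
\item[(b)] The generic fiber of $W^z$ over $T_z$ maps to $\mcY$. Indeed, $\sigma$ is defined on the whole generic fiber of $U\to T$, by hypothesis over $S$ and by properness elsewhere.
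\item[(c)] If $\sigma$ is defined on $\iota(S\times z)$, then all of $W^z$ maps to $\mcY$.
\item[(d)] Over a trait, a rational section of $W^z$ defined near $D^z$ is the handle of a family of broken sections. To construct the family, use the rational section near $D^z$ and its extension as a stable map to $\overline{\mcY}$ away from $D^z$.
\end{enumerate}

\smallskip
\emph{Step 4: a linkage class $c(z)$.} An \emph{approximation at $z$} consists of a trait $\Delta\to T_z$, preserving the generic and closed points, and a rational section of $W^z_\Delta$ which is defined near $D^z$ and specializes to $s_z$. By (b), its generic fiber gives a section of $\mcY$. We show that approximations exist, and that they all give the same linkage class $c(z)$.

Let $f$ be an unobstructed broken section with handle $s_z$. Such an $f$ exists by Lemma \ref{lem:teeth}. Near $f$, the stack $\mfS(W^z)$ is smooth over the normal scheme $T_z$. So $f$ lies on a unique irreducible component, and this component dominates $T_z$. In particular approximations exist, and $\mcY$ has a section. All generizations of $f$ over the generic point of $T_z$ have the same linkage class $c(f)$. Attaching a tree which is free at the point of attachment does not change $c(f)$, because we can drag it.

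It follows that $c(f)$ is the same for all unobstructed $f$ consisting of $s_z$ and teeth on $s_z$: compare two sets of teeth with a third, attached at other points. Call this class $c(z)$.

Now take any approximation and extend it by (d). In the special fiber, attach teeth to the handle until the handle with these teeth is unobstructed. Attach teeth to each tree until it is free at its point of attachment. The resulting curve $f$ has $c(f)=c(z)$. Dragging the new teeth over $\Delta$ shows that the approximation has class $c(z)$.

If $\sigma$ is defined on $\iota(S\times z)$, then (c) shows that $c(z)$ is the class of $s_z$.

\smallskip
\emph{Step 5: $c(z)$ is constant.} As $Z$ is connected, it suffices to compare $z$ with a generization $z'$. Choose a trait in $Z\times_TT_z$ from $z'$ to $z$. By (a) and (d), $\sigma\circ\iota$ is the handle of a family of broken sections over it. Attach and drag teeth so that the special fiber is unobstructed. The family then lies in a single irreducible component of $\mfS(W^z)$, whose generic point $\rho$ has class $c(z)$.

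Thus $\rho$ specializes, along some trait $\Delta'$, to a point over $z'$ with handle $s_{z'}$. This trait factors through $T_{z'}$. Near $D^{z'}$ the fibrations $W^z$ and $W^{z'}$ agree, since both are given by $W_U$. So the handle over $\Delta'$ is an approximation at $z'$, and $c(z')=c(z)$.
\end{proof}

\section{Connectedness of the space of sections}\label{sec:conn}

\begin{thm}\label{thm:linked}
Let $k$ be algebraically closed and let $\mcY$ satisfy Hypothesis \ref{hyp}. Then $\mcY$ has a section, and any two sections are linked.
\end{thm}

\subsection{Existence of a section}

Choose an irreducible curve in $\mcY$ which meets each fiber $\mcY_v$, $v\in S$, transversally at a smooth point $c_v$. Let $C$ be its smooth projective model. We may assume that the separable map $C\to B$ has degree greater than $1$.

Let $\OO$ be the semilocal ring of $B$ at $S$, and let $t$ generate its radical. Choose a generator of $k(C)/K$, integral over $\OO$, whose zeros above $S$ are exactly the $c_v$. Its minimal polynomial $P(w)$ has $0$ as a simple root modulo $t$. So for any $N$ there is an $r\in t\OO$ such that $a=P(r)$ lies in $t^N\OO$. Consider the covers of $B$ given by
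\begin{equation}\label{eq:pencil}
P(w)=\lambda a.
\end{equation}
At $\lambda=0$ we have $C$, and at $\lambda=1$ we have the root $w=r$. The generic member is geometrically integral, since a factorization would specialize to $\lambda=0$.

The element $P'(w)$ divides some $t^j$ in $\OO[w]/P$. Take $N>2j$ and henselize $B\times\AAA^1$ at a point $(v,0)$ with $v\in S$. By Newton's lemma, the algebra defined by $P$ then contains a solution of \eqref{eq:pencil} congruent to $w$ modulo $t$. This solution generates the algebra. So the family \eqref{eq:pencil} is constant on this henselization.

Over a trait $\Delta$ finite over $k[[\lambda]]$, the smooth model of the generic member extends to a stable map $\Gamma\to B$. Near $S$, the normalization of \eqref{eq:pencil} is Nisnevich locally isomorphic to $C\times\Delta$ over $B\times\Delta$. By stability it agrees there with $\Gamma$. The special fiber $\Gamma_0$ therefore consists of a component birational to $C$ and of components contracted to points of $B^0$. After a ramified base change and minimal resolution, every node is replaced by a non-empty chain of rational curves.

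The tautological point of $X(k(C))$ extends to a section of a smooth model over $C$. We can take this model equal to $\mcY\times_BC$ except at the points above $S$ other than the $c_v$. Use the local isomorphisms to glue it, at these points, to $\mcY\times_B\Gamma$. This gives a fibration $W\to\Gamma$.

The special fiber of $W$ has a section. On $C$ take the tautological section, on the old contracted components take constant maps, and on each inserted chain take rational curves joining the two prescribed end points. By Lemma \ref{lem:teeth}, after attaching teeth this section lifts over $\Delta$.

The handle of the lift is a rational map from the geometric generic member of \eqref{eq:pencil} to $\mcY$, defined at the points $w=0$ above $S$. It is defined over the function field of a normal variety $T$ which is proper and dominant over the $\lambda$-line. Apply Proposition \ref{prop:spec}, with $Z$ a point over $\lambda=1$ and $\iota$ the root $r$. For $U$ take the \'etale locus of \eqref{eq:pencil} over a neighborhood of $S\times T$, without the points above $S$ where $w\neq 0$. We conclude that $\mcY$ has a section.

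\subsection{Exchanging two sheets}

Let $s_1$ and $s_2$ be sections, and let $L$ be a very ample line bundle on $B$. By Lemma \ref{lem:teeth} we may replace the $s_i$ by linked sections with $H^1(B,s_i^*\Theta\otimes L^{-1})=0$. Let $M_i$ be the connected component through $s_i$ of the scheme of sections with this vanishing.

For $G\in|L|$, let $\mcY(G)$ be the scheme of sections of $\mcY$ over the finite scheme $G$. It is irreducible, being an iterated affine bundle over a product of fibers. The restriction maps $M_i\to\mcY(G)$ are smooth.

\begin{lem}\label{lem:irr}
After replacing $s_1$ by a linked section, we may assume that $M_1\to\mcY(G)$ has geometrically irreducible generic fiber when $G$ is the geometric generic member of $|L|$.
\end{lem}

\begin{proof}
Write $G=\sum b_j$. Let $\Gamma\to\AAA^1$ be the blow-up of $B\times\AAA^1$ at the points $(b_j,0)$, and let $\widetilde G$ be the strict transform of $G\times\AAA^1$. The $B$-maps $f:\Gamma_u\to\mcY$ with $H^1(f^*\Theta(-\widetilde G))=0$ form a scheme smooth over $\AAA^1\times\mcY(G)$.

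Over $u=0$ this scheme contains the combs with handle $s\in M_1$ and teeth in $\mcR$, where each tooth meets the handle at $0$ and $\widetilde G$ at $\infty$. The combs over a geometric generic point $(y_j)$ of $\mcY(G)$ form a scheme smooth over $M_1$. It is irreducible by Lemma \ref{lem:R}, since each pair $(s(b_j),y_j)$ is generic when $s$ is generic.

So the connected component containing these combs has geometrically irreducible generic fiber over $\mcY(G)$. Its part over $u\neq 0$ is $M_1'\times\Gm$, where $M_1'$ is a component of sections linked to $s_1$. Replace $M_1$ by $M_1'$.
\end{proof}

Put
\[
N=\{(G,s_1',s_2')\in|L|\times M_1\times M_2: s_1'|_G=s_2'|_G\}.
\]
The map $N\to|L|$ is smooth. It is surjective because every $\mcY(G)$ is irreducible. Its generic fiber is geometrically irreducible by Lemma \ref{lem:irr}.

Let $A=H^0(L)\oplus H^0(L^2)$. For $(a,b)\in A$, let $C_{a,b}$ be the double cover $y^2-ay+b=0$ of $B$ in the total space of $L$. The $B$-maps $f:C_{a,b}\to\mcY$ with $H^1(f^*\Theta)=0$ form a scheme smooth over $A$. Scaling $y$ gives compatible actions of $\Gm$ on this scheme and on $A$, with weights $1$ and $2$ on $A$.

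For $g_1\neq g_2$ in $H^0(L)$, the curve $(y-g_1)(y-g_2)=0$ consists of two copies of $B$ glued along $G=\operatorname{div}(g_1-g_2)$. A point $(G,s_1',s_2')$ of $N$ defines a map $f$ from this curve, equal to $s_i'$ on the sheet $y=g_i$. It satisfies $H^1(f^*\Theta)=0$. All these maps form an irreducible family. Let $M$ be the connected component containing them.

\begin{lem}\label{lem:stein}
The generic fiber of $M\to A$ is geometrically irreducible.
\end{lem}

The use of the Stein factorization below is modeled on Koll\'ar's arguments in \cite{Ko2}.

\begin{proof}
Let $Y\to A$ be the normalization of $A$ in the algebraic closure of $k(A)$ in $k(M)$. We must show that this finite map has degree $1$. It is \'etale at every point $y$ in the image of $M$. Indeed, $M\to A$ has \'etale local sections, so the henselian local ring of $Y$ at $y$ retracts onto that of $A$. It is also a domain finite over that ring, so the two are equal.

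The ring $\OO(Y)$ is a graded domain, finite over $\OO(A)$. The squares of the coordinates of $a$, together with the coordinates of $b$, map $\operatorname{Proj}\OO(Y)$ finitely onto a projective space. The linear subspace $b=0$ has positive dimension, so its inverse image is connected \cite[Theorem 2.1]{FL}. Hence the inverse image $Y_0\subset Y$ of $A_0=\{(a,0):a\neq 0\}$ is connected.

Taking $(g_1,g_2)=(a,0)$ gives a map $N\times_{|L|}A_0\to M$. Its source is smooth and surjective over $A_0$, with geometrically irreducible generic fiber. So the induced map to $Y$ factors through a section $A_0\to Y_0$. This section lies in the \'etale locus. It is therefore open and closed in $Y_0$, and hence equal to $Y_0$. Thus $Y\to A$ has a fiber of length $1$.
\end{proof}

Embed $M$ as a dense open subset of a normal variety $T$ proper over $A$. By Lemma \ref{lem:stein}, all fibers of $T\to A$ are connected. Choose $g\in H^0(L)$ without zeros on $S$, and let $Z$ be the fiber over $(g,0)$. Let $\iota$ be the sheet $y=0$. Let $U$ be the component containing $\iota(S\times Z)$ of the \'etale locus of the universal double cover, and let $\sigma$ be the universal map.

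Choose $(\operatorname{div}g,s_1',s_2')\in N$. The two orderings $(g_1,g_2)=(0,g)$ and $(g_1,g_2)=(g,0)$ give two points of $Z\cap M$. Their restrictions to the sheet $y=0$ are $s_1'$ and $s_2'$. By Proposition \ref{prop:spec} these are linked, and so are $s_1$ and $s_2$. This proves Theorem \ref{thm:linked}.\qed

\section{Stable components of the space of sections}\label{sec:stable}

\begin{defn}
Let $V$ be a projective variety over an algebraically closed field. Let $\Pi(V)$ be the abelian group generated by the connected components of the stack of trees in $V$, with the relations $[R\cup R']=[R]+[R']$. It does not change under extension of the algebraically closed field.
\end{defn}

Let $k$ again be any perfect field, and let $\mcY$ satisfy Hypothesis \ref{hyp}. Put $\Pi=\Pi(X_{\bar K})$ and $G=\Aut(\bar K/K)$. We work over $\bar k$.

A section is \emph{free} if it is free at some point of $B^0$. Let $\Sigma$ be the set of connected components of the smooth scheme of free sections. It is non-empty by Theorem \ref{thm:linked} and Lemma \ref{lem:teeth}. Let $\Lambda$ be the set of components of the scheme of free maps from $\PP^1$ to the fibers over $B^0$. We write $0\in\Lambda$ for the component of constant maps.

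Call a broken section \emph{good} if it is unobstructed and is a limit of free sections. It then determines a unique element of $\Sigma$. Good vertical trees are defined in the same way, and they determine elements of $\Lambda$. By Lemma \ref{lem:teeth}, any broken section or vertical tree becomes good, and free at any chosen smooth point, after attaching teeth.

Suppose that $f$ is good, and that $R$ is a good tree which is free at the point where it is attached to $f$. Then $f\cup R$ is good. Indeed, it is unobstructed. By dragging, we can make first $f$ and then $R$ irreducible and free, and such a union smooths to a free curve.

The following construction plays the role of the asymptotically canonical sequence of \cite{T1}.

\begin{constr}
Let $M\in\Sigma$ and $\lambda\in\Lambda$. Consider the broken sections $s\cup\tau\cup R$ with $s\in M$, $\tau\in\mcR$ and $R\in\lambda$, where $\tau$ meets $s$ at $0$ and meets $R$ at $\infty$. They are good. They form an irreducible family by Lemma \ref{lem:R}, since the pair of end points of $\tau$ is generic when $s$ and the pointed curve $R$ are generic. Let $e_\lambda(M)\in\Sigma$ be the component that they determine.

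The operators $e_\lambda$ commute, as one sees by attaching curves in different fibers. Let $\Sigma^+$ be the set obtained from $\Sigma$ by inverting them all. Its elements are fractions $e^{-1}M$, where $e$ is a monomial in the $e_\lambda$. Two components $M$ and $M'$ become equal in $\Sigma^+$ exactly when $eM=eM'$ for some $e$. Since $\mcR$ is defined over $k$, the group $\Gal(\bar k/k)$ acts on $\Sigma^+$.
\end{constr}

\begin{prop}\label{prop:action}
The group $\Pi$ acts transitively on $\Sigma^+$, compatibly with the action of $G$. If a free vertical curve $R$ in the component of a tree of class $\beta\in\Pi$ is attached to a free section $s$, then $[s\cup R]=[s]+\beta$.
\end{prop}

\begin{proof}
Put $\theta(\lambda)=e_\lambda e_0^{-1}\in\Aut(\Sigma^+)$. Let $s$ be a free section and let $R\in\lambda$ be attached to it. We claim that
\begin{equation}\label{eq:attach}
[s\cup R]=\theta(\lambda)[s].
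\end{equation}
After a deformation, the point of attachment is general in $\mcY$, so it equals $\tau(0)$ for some $\tau\in\mcR$. Join $s$, $R$ and $\tau$ through a contracted $\PP^1$. This broken section is good. Sliding $\tau$ along $s$ shows that its component is $e_0[s\cup R]$. Sliding $R$ along $\tau$ shows that its component is $e_\lambda[s]$. This proves \eqref{eq:attach}.

By deformation, \eqref{eq:attach} holds for a good broken section and a good tree which is free at the point of attachment. Applying it twice to a general member of each component in $\Sigma$ gives $\theta(R\cup R')=\theta(R)\theta(R')$ under the same conditions.

For an arbitrary broken section $f$, attach teeth $R_i$ to get a good one $f'$, and put
\[
[f]=\prod_i\theta(R_i)^{-1}[f'].
\]
Define $\theta(R)$ for an arbitrary vertical tree in the same way. These definitions do not depend on the teeth, as one sees by comparing two choices with a third. They are locally constant in families, since teeth can be dragged. The formulas $[f\cup R]=\theta(R)[f]$ and $\theta(R\cup R')=\theta(R)\theta(R')$ now hold without restriction.

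In particular $\theta$ defines a homomorphism $\Pi\to\Aut(\Sigma^+)$, which is $G$-equivariant by construction. Every $\lambda$ dominates $B^0$, so the image contains $\theta(R)$ for every vertical tree $R$. Hence linked sections lie in one orbit. By Theorem \ref{thm:linked}, this orbit contains the image of $\Sigma$. Finally, \eqref{eq:attach} gives $e_0=\theta(\mcR)$. So every $e_\lambda$ lies in the image of $\Pi$, and the orbit is all of $\Sigma^+$.
\end{proof}

We will use the following consequence of the construction. Let $d$ and $\chi$ be locally constant functions on broken sections and on vertical trees, with values in an abelian group, such that $d(f\cup R)=d(f)+\chi(R)$. Then $d$ extends to $\Sigma^+$, and
\begin{equation}\label{eq:degree}
d(c+\beta)=d(c)+\chi(\beta)\qquad(c\in\Sigma^+,\ \beta\in\Pi).
\end{equation}

\begin{lem}\label{lem:fixed}
If $\Gal(\bar k/k)$ has a fixed point in $\Sigma^+$, then the scheme of sections of $\mcY$ has a geometrically irreducible component defined over $k$.
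\end{lem}

\begin{proof}
All Galois orbits in $\Sigma$ and $\Lambda$ are finite. Write the fixed point as $e^{-1}M$. Multiplying $e$ and $M$ by the other conjugates of $e$, we may assume that $e$ is invariant. The finitely many conjugates of $M$ are then equal in $\Sigma^+$. So they become equal in $\Sigma$ after applying a monomial $e'$, which we may again take to be invariant. Then $e'M$ is invariant.
\end{proof}

\section{Hasse principle for complete intersections}\label{sec:ci}

\subsection{Geometry of complete intersections}

The main case of the next lemma follows an argument of Tian and Zong \cite{TZ}. Conics on varieties of index one need a separate treatment.

\begin{lem}\label{lem:ci}
Let $V\subset\PP^N$ be a smooth Fano complete intersection of dimension $m\geq 3$ over an algebraically closed field. The degree gives an isomorphism $\Pi(V)\cong\ZZ$.
\end{lem}

\begin{proof}
Let $d_j$ be the degrees of the equations, and let $i=N+1-\sum d_j\geq 1$ be the index. The scheme of lines has expected dimension $m+i-3\geq 1$. It is non-empty and connected by \cite[Th\'eor\`eme 2.1]{DM}. By induction on the degree, it suffices to show that every connected component $\mathcal M$ of $\overline{\mathcal M}_{0,0}(V,e)$, $e\geq 2$, contains a map with reducible domain. Suppose that $\mathcal M$ contains none.

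Assume first that $ie\geq 3$. Let $Q\subset\PP(H^0(\PP^1,\OO(e))^{N+1})$ be the set of tuples of binary forms which satisfy the equations of $V$. It is cut out by $\sum(ed_j+1)$ equations, so it has expected dimension $ie+m$. By Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA2}, it remains connected after removing any closed subset of dimension less than $ie+m-1$. This applies to the set $Q_0$ of tuples $l^ex$, with $l$ a linear form and $x\in V$, which has dimension $m+1$.

The morphisms belonging to $\mathcal M$ form a non-empty open subset $Q_1\subset Q\setminus Q_0$. It is also closed there. Indeed, $\mathcal M$ is proper, so a one-parameter family in $Q_1$ can be written as $f_t\circ g_t$, where $f_t$ tends to a morphism and $g_t\in\mathrm{PGL}_2$. The limit of $g_t$ is a matrix of rank $2$ or $1$, and accordingly the limit of the family lies in $Q_1$ or $Q_0$. But $l_1^{e-1}l_2x$ lies in neither set when $l_1$ and $l_2$ are independent. This is a contradiction.

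Now let $i=1$ and $e=2$. Double covers of lines degenerate to reducible maps. So $\mathcal M$ gives a connected component of the Hilbert scheme of conics on $V$ containing no singular conic. Let $A$ be the affine space of tuples of equations, and let $I\to A$ be the relative Hilbert scheme of conics. It is irreducible, being a vector bundle over the Hilbert scheme of conics in $\PP^N$. If the closed locus of singular conics surjects onto $A$, it also surjects onto the Stein factorization of $I\to A$. It then meets every connected component of every fiber. So it suffices to find one singular conic on each smooth $V$ of this type.

Suppose that there is none, and let $\mathcal U\to V$ be the universal line. This map is injective, since no two lines meet. It is unramified, since a section of $N_{l/V}$ vanishing at a point would give a subbundle $\OO(1)$, hence a plane double line in $V$. So it is a closed immersion, and $\mathcal U$ has dimension at least $m-1$ everywhere.

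As $\Pic V=\ZZ$, the $\PP^1$-bundle $\mathcal U$ is not all of $V$. The scheme of lines therefore has the expected dimension and is a local complete intersection. It follows that $\mathcal U$ is an effective Cartier divisor on $V$, necessarily ample. For a line $l$, adjunction gives
\[
-2=\deg\omega_{\mathcal U}|_l=-1+\mathcal U\cdot l\geq 0,
\]
a contradiction.
\end{proof}

\subsection{An invariant component}

\begin{prop}\label{prop:ci}
Let $k$ be a perfect field and let $\mcY$ satisfy Hypothesis \ref{hyp}. Suppose that $X_{\bar K}$ is a complete intersection of dimension at least $3$. Then the scheme of sections of $\mcY$ has a geometrically irreducible component defined over $k$.
\end{prop}

\begin{proof}
An SRC complete intersection is Fano, so $\Pi\cong\ZZ$. The degree with respect to an ample line bundle on $\mcY$ is a Galois invariant function on $\Sigma^+$. It is injective by Proposition \ref{prop:action} and \eqref{eq:degree}. Thus every point of $\Sigma^+$ is fixed, and Lemma \ref{lem:fixed} applies.
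\end{proof}

\section{Hasse principle with the Brauer--Manin obstruction}\label{sec:bm}

\subsection{Rational curves and one-cycles}

In this subsection $V$ is an SRC variety of dimension $m$ over an algebraically closed field. We write $A_1(V)$ for its group of one-cycles modulo algebraic equivalence. The surjectivity in the next statement is due to Tian and Zong \cite{TZ}.

\begin{prop}\label{prop:A1}
The natural map $\Pi(V)\to A_1(V)$ is an isomorphism.
\end{prop}

\begin{proof}
Let $\mfM$ be the stack of maps from projective nodal curves to $V$. We construct a locally constant function $\kappa:\mfM\to\Pi(V)$ which lifts the cycle class, sends a tree to its class, and is the sum of its values on the normalized components.

If all components of the domain of $f$ are rational, let $\kappa(f)$ be the sum of the classes of their normalizations. This is invariant under specialization, as one sees by normalizing a family along the nodes of its generic fiber.

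Call $f:C\to V$ \emph{degenerable} if it specializes in $\mfM$ to a map $f_0$ with rational components. We claim that $\kappa(f_0)$ depends only on $f$. Normalizing as before, we may assume that $C$ is smooth and connected. The specialization gives a trait $\Delta$ over which $C$ has a nodal model whose special fiber has rational components. Then the stable limit over $\Delta$ of any broken section of $V\times C\to C$ has rational components. Let $\kappa_\Delta$ be the value of $\kappa$ on this limit.

The function $\kappa_\Delta$ is constant on connected components of $\mfS(V\times C)$. Indeed, the closure of such a component in the stack of stable maps is proper over $\Delta$, so it has connected special fiber. Also $\kappa_\Delta$ vanishes on constant sections and increases by $[R]$ when a tree $R$ is attached. Proposition \ref{prop:action}, applied to $V\times C$, gives $[f]=[\text{constant}]+\beta$ for some $\beta\in\Pi(V)$. By \eqref{eq:degree}, $\kappa(f_0)=\kappa_\Delta(f)=\beta$ for every $\Delta$. This proves the claim, and we put $\kappa(f)=\kappa(f_0)$.

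Now let $f:C\to V$ be arbitrary, with $C$ connected. Choose a family $\Gamma\to T$ over an irreducible base which has $C$ as one fiber, in which the nodes of $C$ persist, and which has another fiber with rational components. Apply Lemma \ref{lem:teeth} to $V\times\Gamma$. After attaching teeth $R_i$, we get an unobstructed map $f'$ which deforms to a broken section $f''$ over the generic fiber of $\Gamma$. By stable reduction, $f''$ is degenerable. Put
\[
\kappa(f)=\kappa(f'')-\sum_i[R_i].
\]

The map $f'$ is also unobstructed as a map to $V$, so it lies on a unique irreducible component of $\mfM$. Every degenerable generization of $f'$ has the same $\kappa$ as the generic point of this component. Dragging teeth now shows that $\kappa(f)$ is independent of the choices and is locally constant. With enough teeth, the part of $f''$ over each normalized component of $C$ computes $\kappa$ of that component. This gives additivity, and we extend $\kappa$ additively to disconnected curves.

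Since $\kappa$ lifts the cycle class, $\Pi(V)\to A_1(V)$ is surjective. An element of the kernel can be written as $[R_1]-[R_2]$ for two trees, by adding to both sides a rational curve meeting all the curves involved. By \cite[Theorem 1]{KT}, algebraically equivalent maps from nodal curves can be placed in one connected family of nodal curves after attaching to each a copy of the same map $E\to V$. Hence $[R_1]+\kappa(E)=[R_2]+\kappa(E)$, and the element is zero.
\end{proof}

The variety $V$ is simply connected by a theorem of Koll\'ar (see \cite[3.6]{De}), and $H^1(V,\OO_V)=0$ by \cite{Go}. In particular its Picard scheme is \'etale and $\Pic V$ is finitely generated. The next lemma is the usual argument of Bloch and Srinivas.

\begin{lem}\label{lem:torsion}
Let $\nu$ be the torsion order of $V$. The kernel and cokernel of $A_1(V)\to\Hom(\Pic V,\ZZ)$ are killed by $\nu$. If $n$ is prime to $\nu$, then
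\[
\Pic(V)/n\cong\Hom(A_1(V),\ZZ/n).
\]
\end{lem}

\begin{proof}
Write $\nu(\Delta_V-V\times\mathrm{pt})\sim Z$, with $Z$ supported on $D\times V$. Let $D_i$ be the components of $D$, and let $\gamma_i\in A_1(V)$ be the class of the fiber of $Z$ over a general point of $D_i$. By the moving lemma, a one-cycle can be moved to meet $D$ only at such points. Letting $Z$ act in the two directions gives
\[
\nu\beta=\sum_i(D_i\cdot\beta)\gamma_i,\qquad \nu L=\sum_i(L\cdot\gamma_i)D_i
\]
for $\beta\in A_1(V)$ and $L\in\Pic V$. Both assertions follow from these formulas.
\end{proof}

At primes dividing $\nu$ we use the following result.

\begin{thm}[Tian--Xu \cite{TX}]\label{thm:TX}
For every prime $\ell$ invertible in the ground field, the cycle class map $A_1(V)\otimes\ZZ_\ell\to H^{2m-2}(V,\ZZ_\ell(m-1))$ is bijective.
\end{thm}

As $V$ is simply connected, $H^{2m-1}(V,\ZZ_\ell)=0$. So Poincar\'e duality gives
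\begin{equation}\label{eq:dual}
H^2(V,\mu_{\ell^r})\cong\Hom(A_1(V),\ZZ/\ell^r).
\end{equation}
Together with Lemma \ref{lem:torsion}, the theorem also shows that $A_1(V)$ is finitely generated modulo its $p$-primary torsion, where $p$ is the characteristic. This torsion vanishes if $p\nmid\nu$.

\subsection{An invariant component}

Let $k$ be a finite field, or an infinite ultraproduct of finite fields. Let $\phi$ be the Frobenius generator of $\Gal(\bar k/k)\cong\widehat\ZZ$, and let $p$ be the characteristic exponent. In both cases $K$ has cohomological dimension at most $2$, and there are isomorphisms $\inv_v:\Br K_v\to\QQ/\ZZ$. Torsors over $k$ under the Jacobian of $B$ are trivial, so there is an exact sequence
\begin{equation}\label{eq:cft}
0\to\Br K\to\bigoplus_v\Br K_v\to\QQ/\ZZ\to 0;
\end{equation}
see \cite[I, Appendix A]{Mi}. The set $X(\AAA)^{\Br}$ is defined as usual. Cohomology with coefficients in $\mu_n$ is flat cohomology.

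\begin{prop}\label{prop:bm}
Let $x\in X(\AAA)^{\Br}$. The model $\mcY$ of Lemma \ref{lem:model} can be chosen so that its scheme of sections has a geometrically irreducible component defined over an extension of $k$ of $p$-power degree. If the torsion order $\nu$ of $X_{\bar K}$ is invertible in $k$, the component can be defined over $k$.
\end{prop}

\begin{proof}
Identify $\Pi$ with $A_1(X_{\bar K})$, and let $\Pi_G$ be its group of coinvariants. Let $\Phi$ be the torsion subgroup of $\Pi_G$ if $\nu$ is invertible, and the prime-to-$p$ part of this subgroup otherwise. By the finite generation just noted, $\Phi$ is finite. There are finitely many characters $\chi:\Pi_G\to\ZZ/n$ which separate its elements, where each $n$ is a prime power and is prime to $p$ unless $\nu$ is invertible.

\smallskip
\emph{Step 1: each $\chi$ comes from a class $\alpha\in H^2(X,\mu_n)$.} The Picard scheme is \'etale, so $\Pic X_{K^s}=\Pic X_{\bar K}$. By Lemma \ref{lem:torsion} or \eqref{eq:dual}, the character $\chi$ is given by a $G$-invariant class in $H^2(X_{K^s},\mu_n)$. This class lifts to $X$ by the Hochschild--Serre spectral sequence. For $n$ prime to $p$, this is because $H^1(X_{K^s},\mu_n)=0$ and $H^3(K,\mu_n)=0$. For $n$ a power of $p$, we have $H^2(X,\mu_n)=H^1_{\text{\'et}}(X,\Gm/n)$, and $G$ has $p$-cohomological dimension at most $1$.

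\smallskip
\emph{Step 2: the classes $\alpha$ extend to a model.} Let $\bar\alpha$ be the image of $\alpha$ in $\Br X$. Enlarge $S$ so that $\bar\alpha$ extends to the smooth projective model over $B^0$. Then $\bar\alpha(x_v)=0$ for $v\notin S$. By the hypothesis on $x$ and \eqref{eq:cft}, we can change $\alpha$ by an element of $H^2(K,\mu_n)$, unramified over $B^0$, so that $\bar\alpha(x_v)=0$ for all $v$.

Let $v\in S$. The class $\bar\alpha$ vanishes on the henselization of $X_{K_v}$ at $x_v$. So it vanishes on an \'etale neighborhood $X'$ having a $K_v$-point over $x_v$. Let $\widehat K$ be the completion of $K(X)$ along the divisor $\mcY_v$. After enough dilatations, the tautological point of $X(\widehat K)$ is so close to $x_v$ that it lifts to $X'$ by Hensel's lemma. Then $\bar\alpha$ vanishes over $\widehat K$.

It follows that a maximal order over the local ring of $\mcY_v$, in a central simple algebra representing $\bar\alpha$, is an Azumaya algebra. So $\bar\alpha$ extends to $\mcY$ once we remove a proper closed subset from each fiber over $S$. This preserves Hypothesis \ref{hyp}. Since $\Pic\mcY\to\Pic X$ is surjective, the Kummer sequence shows that $\alpha$ extends to $H^2(\mcY,\mu_n)$. We do this for all the $\chi$ at once.

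\smallskip
\emph{Step 3: the fixed point.} A projective nodal curve $C$ over an algebraically closed field has $H^2(C,\mu_n)=\Pic(C)/n$. So $\alpha$ has a degree in $\ZZ/n$ on every broken section and every tree. This degree is locally constant. Indeed, after normalizing and resolving a family over a trait, the total space has trivial Brauer group \cite[Th\'eor\`eme 3.1]{Gr}, so $\alpha$ comes from a line bundle on it. We obtain a Galois invariant function on $\Sigma^+$ satisfying \eqref{eq:degree} for the character $\chi$. Each line bundle on $\mcY$ gives such a function with values in $\ZZ$.

Choose $c\in\Sigma^+$. By Proposition \ref{prop:action}, $\phi c=c+\beta$ for some $\beta\in\Pi$. Let $o$ be the image of $\beta$ in $\Pi_G$. The invariant functions show that $o$ has degree zero on $\Pic X$ and that every $\chi(o)$ vanishes. By Lemma \ref{lem:torsion}, $\Pi_G\otimes\QQ$ is dual to $\Pic(X)\otimes\QQ$, so $o$ is torsion. Hence $o$ has $p$-power order, and $o=0$ if $\nu$ is invertible.

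The action of $\Pi$ on $\Sigma^+$ factors through the group $\Pi'$ of coinvariants under $\Aut(\bar K/\bar kK)$, and $\Pi_G=\Pi'/(1-\phi)\Pi'$. If $o=0$, write $\beta=(1-\phi)\beta'$ in $\Pi'$. Then $c+\beta'$ is fixed by $\phi$, and Lemma \ref{lem:fixed} applies.

In general, the torsion subgroup of $\Pi_G$ is $H^1(k,\Pi')$. A class of $p$-power order in this group vanishes on the prime-to-$p$ part of $\widehat\ZZ$, hence on $p^a\widehat\ZZ$ for some $a$. This means that
\[
(1+\phi+\dots+\phi^{p^a-1})\beta=(1-\phi^{p^a})\beta'
\]
for some $\beta'\in\Pi'$. Then $c+\beta'$ is fixed by $\phi^{p^a}$, and we apply Lemma \ref{lem:fixed} over the extension of degree $p^a$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:ci}(1) and Theorem \ref{thm:bm}]
By the Lang--Weil estimate, a geometrically irreducible variety over a finite field has points over every extension of large degree. Apply this to the component given by Lemma \ref{lem:model} and Proposition \ref{prop:ci}, or to the one given by Proposition \ref{prop:bm}. For complete intersections of dimension at least $3$, no condition on the ad\`elic point is used.
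\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniform} and Theorem \ref{thm:ci}(2)]
We use ultraproducts, as suggested in a similar setting in \cite{KS}. Suppose that there are counterexamples $X_i$ over fields $k_i(B_i)$, with $\#k_i\to\infty$. Choose $x_i\in X_i(\AAA)^{\Br}$. A non-principal ultraproduct $k$ of the $k_i$ is perfect, and every geometrically irreducible $k$-variety has a $k$-point \cite{FJ}. Since the genus and the height are bounded, the given data define a curve $B$ over $k$ and a point of $H(K)$, where $K=k(B)$. Let $X$ be the fiber over this point. It is admissible.

A closed point $v$ of $B$ is represented by closed points $v_i$ of the $B_i$, of the same degree. In the ultraproduct of the completions at the $v_i$, the elements whose valuation is bounded below by an integer form a henselian valuation ring $R_v$. It contains $K$ and has residue field $K_v$. By properness, the components of the $x_i$ at the $v_i$ define a point $x_v^*\in X(R_v)$. Let $x_v\in X(K_v)$ be its reduction.

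We check that $(x_v)\in X(\AAA)^{\Br}$. An Azumaya algebra $\alpha$ on $X$ extends to a smooth projective model outside a finite set $S$. It is the ultraproduct of Azumaya algebras $\alpha_i$ on the $X_i$, which extend in the same way outside $\{v_i:v\in S\}$. For $v\in S$, write $\alpha(x_v)$ as the cyclic algebra given by an unramified extension and a power of a uniformizer. Since $\Br R_v=\Br K_v$, the same cyclic algebra represents $\alpha(x_v^*)$. By \L o\'s's theorem, $\alpha_i(x_i)$ has invariant $\inv_v\alpha(x_v)$ at $v_i$ for almost all $i$. Therefore $\sum_v\inv_v\alpha(x_v)=0$.

By Proposition \ref{prop:ci} or Proposition \ref{prop:bm}, there is a geometrically irreducible $k$-variety of sections. It has a $k$-point, so $X(K)\neq\emptyset$. Then almost all the $X_i$ have a rational point, which is a contradiction. This proves Theorem \ref{thm:uniform}.

For Theorem \ref{thm:ci}(2), note that there are finitely many Fano multidegrees for a given $N$. For each, let $H$ be the open set, in the projective space of tuples of equations over $\ZZ$, on which the complete intersection is SRC. Repeat the argument. Only Proposition \ref{prop:ci} is used, so the $x_i$ may be arbitrary ad\`elic points.
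\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:low}]
In dimension $2$ the variety is geometrically rational, so it is SRC with torsion order $1$. A very free curve on a smooth hyperplane section is very free on the ambient variety, so $X$ is SRC in every dimension at least $2$. Assume that $X(\AAA)\neq\emptyset$, and that $X(\AAA)^{\Br}\neq\emptyset$ if $X$ is a surface. By Theorems \ref{thm:ci} and \ref{thm:bm}, $X(K_n)\neq\emptyset$ for all large $n$.

We descend as in \cite[\S 3]{T1}. For a cubic, take $n$ to be a power of $2$. The line through two conjugate quadratic points either lies on the cubic or meets it in a third, rational, point. So a point descends through each step of the tower. For an intersection of two quadrics, take $n$ odd. A point then descends by the theorems of Springer and Amer--Brumer, which hold in every characteristic \cite[\S\S 17--18]{EKM}.
\end{proof}

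\end{document}
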